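\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\Mt}{\widetilde{M}}

\title{Convergence of Poincar\'e series for Riemann surfaces bounding mean convex three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A boundary component of genus $g\ge2$ of a compact orientable three-manifold with nonnegative scalar curvature and nonnegative boundary mean curvature has a distinguished Schottky uniformization. Its limit set is shown to have Hausdorff dimension less than one, so that the classical Poincar\'e series for the abelian differentials converge absolutely. The bound is optimal in every genus, already for mean convex domains in $\R^3$. It applies to all embedded minimal surfaces of genus at least two in the three-sphere and in flat three-tori. A sharper estimate bounds the terms of the series by integrals of the mean curvature. The proof uses the Szeg\H{o} kernel of the Schottky covering.
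\end{abstract}

\tableofcontents

\section{Introduction}

Near the end of the nineteenth century Schottky \cite{Sch} and Burnside \cite{Bu} expressed the function theory of a compact Riemann surface $\Sigma$ through sums over a free group of M\"obius transformations. Suppose that $\Sigma=\Omega/\Gamma$, where $\Gamma$ is a Schottky group with limit set $\Lambda$ and $\Omega=\Ch\setminus\Lambda$. The fundamental bi-differential is then given formally by
\begin{equation}\label{eq:B}
B(z,w)=\sum_{\gamma\in\Gamma}\frac{\gamma'(w)\,dz\,dw}{(z-\gamma w)^2},
\end{equation}
and the holomorphic differentials and their periods follow by integration. The series converges absolutely exactly when
\begin{equation}
\delta(\Gamma):=\dim_{\rm H}\Lambda<1 .
\end{equation}
This condition can fail, as Myrberg \cite{My} and Akaza \cite{Ak} showed.

Bobenko \cite{Bo} made these series the basis of an effective approach to finite-gap solutions of the KP equation. They have since been used in many computations with Riemann surfaces (see \cite[Ch.~5]{BBEIM} and \cite{BK}). A surface of genus $g\ge2$ has infinitely many Schottky uniformizations, one for each way of realizing it as the boundary of a handlebody. The \emph{convergence problem} is to recognize those for which $\delta<1$. The classical sufficient conditions require either that the circles defining $\Gamma$ be well separated, or that $\Gamma$ be Fuchsian, as it is for real curves of dividing type.

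Here we solve this problem for the uniformizations that come from mean convex surfaces. Let $M$ be a compact, connected, oriented Riemannian three-manifold with boundary. Write $R$ for its scalar curvature and $H$ for the mean curvature of $\partial M$, normalized so that $H=2$ for the unit ball in $\R^3$. We assume that
\begin{equation}\label{eq:hyp}
R\ge0,\qquad H\ge0 .
\end{equation}
Let $\Sigma$ be a component of $\partial M$ of genus $g\ge2$, with its induced conformal structure. Each component of the preimage of $\Sigma$ in the universal covering $\Mt$ is a Schottky covering $\Omega\to\Sigma$ (Lemma \ref{lem:top}). We call its deck group $\Gamma$ the \emph{Schottky group of $(M,\Sigma)$}.

The closest earlier result is the theorem of Schoen and Yau \cite{SY} on locally conformally flat manifolds (see also Nayatani \cite{Na}). Applied to the double of $M$, it gives $\delta\le\frac12$ when $M$ is locally conformally flat and $\partial M$ is totally geodesic. In that case $\Mt$ develops conformally into $S^3$, and $\Gamma$ acts on it by M\"obius transformations. Under (\ref{eq:hyp}) alone there is no developing map, and the only link between $M$ and $\Gamma$ is the conformal class of $\Sigma$.

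To state our result, fix a point $o$ of hyperbolic three-space and put $|\gamma|=\operatorname{dist}(o,\gamma o)$. For $x,y\in\Omega$ let
\begin{equation}
d_H(x,y)=\inf\int H\,ds ,
\end{equation}
where $ds$ is the arc length induced from $\Mt$ and the infimum is taken over paths in $\Omega$ from $x$ to $y$.

\begin{theorem}\label{thm:main}
Assume {\rm(\ref{eq:hyp})}, and let $\Gamma$ be the Schottky group of $(M,\Sigma)$. Then
\[
\delta(\Gamma)<1 .
\]
More precisely, there is $\varepsilon>0$ such that, for every $x\in\Omega$,
\begin{equation}\label{eq:main}
\sum_{\gamma\in\Gamma}\exp\bigl(d_H(x,\gamma x)-(1-\varepsilon)|\gamma|\bigr)<\infty .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $g\ge2$, the supremum of $\delta(\Gamma)$ over smooth handlebodies $M\subset\R^3$ of genus $g$ with $H>0$ is equal to $1$.
\end{theorem}

The proof of Theorem \ref{thm:main} has three steps.
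\begin{enumerate}
\item We prove a weighted $L^2$ estimate for the $\bar\partial$ operator on half-differentials on $\Omega$. For compact manifolds with $H>0$ this estimate is due to Hijazi and Montiel \cite{HM}. We adapt their proof, which uses Witten's method \cite{Wi}, to the covering $\Mt$ and allow $H$ to vanish.
\item The estimate gives $\Omega$ a unique Szeg\H{o} kernel that is square integrable away from its pole. Multiplying this kernel by a bounded holomorphic function shows that the function is constant. Hence $\Lambda$ has analytic capacity zero, and $\delta\le1$.
\item Exponential weights, used in the manner of Agmon \cite{Ag} and Brooks \cite{Br1}, improve $\delta\le1$ to (\ref{eq:main}).
\end{enumerate}

\begin{remark}
The theorem concerns the particular uniformization determined by $M$. It does not settle the wider question, discussed in \cite[Ch.~5]{BBEIM}, of whether every Riemann surface has some uniformization with convergent series.\footnote{An affirmative answer is asserted in the preprint \cite{Hou}. We neither use nor confirm that assertion.} With regard to the fill-in problem for nonnegative scalar curvature \cite{Gr}, it gives a conformally invariant necessary condition. We do not claim that this condition is sufficient.
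\end{remark}

Section 2 collects what is needed about Schottky groups, the topology of $M$, and spinors. Section 3 carries out the three steps and shows that the $\bar\partial$ estimate is equivalent to $\delta<1$ (Proposition \ref{prop:criterion}). Section 4 proves Theorem \ref{thm:sharp} and gives the applications to minimal and constant mean curvature surfaces.

\section{Background. Schottky groups and spinors}

\subsection{Schottky coverings}

Let $a_1,\dots,a_g$ be disjoint, homologically independent, smooth simple closed curves on a compact Riemann surface $\Sigma$ of genus $g\ge2$. By Koebe's retrosection theorem, the covering defined by their normal closure in $\pi_1\Sigma$ is $\Omega\to\Omega/\Gamma$ for a Schottky group $\Gamma$, unique up to conjugation \cite{Ma}. The lifts of the $a_j$ cut $\Omega$ into spheres with $2g$ holes, joined in the pattern of a tree. These lifts therefore generate $H_1(\Omega,\Z)$.

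We use two results of Sullivan \cite{Su1}, valid for all non-elementary convex cocompact groups.
\begin{itemize}
\item[(S1)] The series $\sum_\gamma e^{-t|\gamma|}$ converges if and only if $t>\delta$.
\item[(S2)] The set $\Lambda$ is Ahlfors regular of dimension $\delta$. In particular, for $0<t\le r$, the points of a spherical disc of radius $r$ that lie within distance $t$ of $\Lambda$ have area at most $Cr^\delta t^{2-\delta}$.
\end{itemize}

Take $o$ to be the centre of the ball model, and let $\|\gamma'\|$ denote the spherical derivative. With $y=\gamma^{-1}o$ we have $\|\gamma'(z)\|=(1-|y|^2)/|z-y|^2$. The orbit of $o$ accumulates only on $\Lambda$. Hence, for each compact $F\subset\Omega$,
\begin{equation}\label{eq:dist}
\|\gamma'(z)\|\asymp e^{-|\gamma|}\qquad(z\in F,\ \gamma\in\Gamma),
\end{equation}
where $\asymp$ means that the ratio lies between two positive constants.

If $d$ is the distance of a $\Gamma$-invariant Riemannian metric on $\Omega$ and $x\in\Omega$, then
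\begin{equation}\label{eq:SM}
|\gamma|\le C\,d(x,\gamma x)+C .
\end{equation}
Indeed, $|\gamma|$ is at most a constant times the word length of $\gamma$, and the \v{S}varc--Milnor lemma applies to the action on $\Omega$.

\subsection{Topology of mean convex three-manifolds}

Carlotto and Li \cite{CL} proved that a compact, connected, orientable three-manifold with boundary that admits a metric with $R>0$ and $H>0$ is an interior connected sum of handlebodies, spherical space forms and copies of $S^2\times S^1$. A standard deformation reduces our hypothesis to theirs.

\begin{lemma}\label{lem:top}
Assume {\rm(\ref{eq:hyp})}, and let $\Sigma$ be a boundary component of genus $g\ge2$. The kernel of $\pi_1\Sigma\to\pi_1M$ is the normal closure of $g$ disjoint, homologically independent simple closed curves $a_j$ that bound properly embedded discs in $M$. The image of $\pi_1\Sigma$ is free of rank $g$.
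\end{lemma}

\begin{proof}
Let $\lambda$ be the lowest eigenvalue, relative to $\int_Mu^2$, of the form
\[
Q(u)=\int_M(8|\nabla u|^2+Ru^2)+2\int_{\partial M}Hu^2 .
\]
It is positive unless $R\equiv0$ and $H\equiv0$. In that case $\lambda=0$ is a simple eigenvalue with constant eigenfunction. Under a variation $k$ of the metric,
\[
\operatorname{vol}(M)\,\dot\lambda=\frac{d}{dt}\Bigl(\int_MR+2\int_{\partial M}H\Bigr)
=-\int_M\langle{\rm Ric},k\rangle-\int_{\partial M}\langle{\rm II},k\rangle ,
\]
where ${\rm II}$ is the second fundamental form. The tensors ${\rm Ric}$ and ${\rm II}$ cannot both vanish identically, since $\Sigma$ would then be flat. So in every case some metric on $M$ has $\lambda>0$.

For this metric and small $\eta>0$, the form $Q(u)-\eta\int_{\partial M}u^2$ still has a positive lowest eigenvalue. Its positive eigenfunction satisfies
\[
-8\Delta u+Ru>0,\qquad 4\partial_\nu u+Hu>0,
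\]
where $\nu$ is the outward unit normal. Multiplying the metric by $u^4$ gives $R>0$ and $H>0$.

By \cite{CL}, $\Sigma$ bounds a handlebody summand of $M$, whose fundamental group is a free factor of $\pi_1M$. Take for the $a_j$ a complete system of meridians of that handlebody.
\end{proof}

The deformed metric is used only in this lemma. From now on $M$ carries its original metric.

\subsection{The boundary Dirac operator}

Let $N$ be a Riemannian spin three-manifold with boundary, with spinor bundle $S$ and Dirac operator $D$. Along $\partial N$ the bundle $S$ splits orthogonally into the two eigenbundles $S^\pm$ of Clifford multiplication by $\nu$. We write $\psi^\pm$ for the corresponding components of $\psi|_{\partial N}$.

For an orthonormal tangent frame $e_1,e_2$ of $\partial N$, put
\[
A=\sum_{a=1}^2\nu\cdot e_a\cdot\nabla_{e_a}+\frac H2 .
\]
This is the intrinsic Dirac operator of $\partial N$. It is symmetric and interchanges $S^+$ and $S^-$. Define
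\begin{equation}
E(\psi)=\int_N\Bigl(|\nabla\psi|^2+\frac R4|\psi|^2\Bigr)+\int_{\partial N}\frac H2|\psi|^2 .
\end{equation}
For compactly supported $\psi$ of Sobolev class $H^1$, the integrated Lichnerowicz formula \cite{HMZ} reads
\begin{equation}\label{eq:Lich}
E(\psi)=\int_N|D\psi|^2+2\operatorname{Re}\int_{\partial N}\langle A\psi^+,\psi^-\rangle .
\end{equation}
The conditions $\psi^+=0$ and $\psi^-=0$ are local elliptic boundary conditions for $D$, and each is the adjoint of the other \cite{BB,HM}.

We label the eigenbundles so that $S^+$ is the holomorphic square root $K^{1/2}$ of the canonical bundle defined by the induced spin structure. Let $z$ be a local coordinate in which the boundary metric is $\rho\,|dz|$. For $\phi=f\,(dz)^{1/2}$,
\begin{equation}\label{eq:local}
|\phi|^2=\rho^{-1}|f|^2,\qquad |A\phi|^2=4\rho^{-3}|f_{\bar z}|^2 .
\end{equation}

\section{The dimension bound}

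\subsection{An estimate for half-differentials}

\begin{definition}
Let $X$ be a connected Riemann surface with a spin structure $K^{1/2}$. A smooth conformal metric $m\,|dz|$ on $X$ is \emph{admissible} if it is complete and
\begin{equation}\label{eq:adm}
\int_X m\,|f|^2\,d^2z\le16\int_X m^{-1}|f_{\bar z}|^2\,d^2z
\end{equation}
for every compactly supported smooth section $f\,(dz)^{1/2}$ of $K^{1/2}$.
\end{definition}

Here $d^2z$ is Lebesgue measure, and both integrands are independent of the coordinate. By approximation, (\ref{eq:adm}) extends to compactly supported Lipschitz sections.

\begin{proposition}\label{prop:est}
Let $N$ be a connected, metrically complete, Riemannian spin three-manifold with nonempty boundary, with $R\ge0$ and $H\ge0$. Let $U$ be a positive smooth function on $\partial N$ such that
\begin{equation}\label{eq:U}
E(\psi)\ge\int_{\partial N}U|\psi|^2
\end{equation}
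for all compactly supported smooth $\psi$. Then every compactly supported smooth section $\phi$ of $S^+$ satisfies
\begin{equation}\label{eq:HM}
\int_{\partial N}U|\phi|^2\le\int_{\partial N}U^{-1}|A\phi|^2 .
\end{equation}
Equivalently, {\rm(\ref{eq:adm})} holds on each boundary component with $m=2U\rho$.
\end{proposition}

\begin{proof}
We first show that the spinors $D\psi$, where $\psi$ is smooth and compactly supported with $\psi^+=0$, are dense in $L^2(N,S)$.

Let $\eta\in L^2(N,S)$ be orthogonal to all of them. Then $\eta$ is a weak solution of $D\eta=0$ with the adjoint boundary condition $\eta^-=0$. Regularity for local elliptic boundary conditions is a local statement, so $\eta$ is locally of class $H^1$ up to the boundary.

By completeness there are compactly supported functions $\chi_n$ with $|\nabla\chi_n|\le1/n$ that equal $1$ on sets exhausting $N$. The boundary term in (\ref{eq:Lich}) vanishes for $\chi_n\eta$, and therefore
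\[
E(\chi_n\eta)=\int_N|\nabla\chi_n|^2|\eta|^2\longrightarrow0 .
\]
Since $R\ge0$ and $H\ge0$, this shows that $\eta$ is parallel. By (\ref{eq:U}) it also vanishes on $\partial N$. Hence $\eta=0$, which proves the density.

Now extend $\phi$ to a compactly supported smooth spinor on $N$, and let $\tau>0$. By density we can correct this extension to a compactly supported smooth $\psi$ with $\psi^+=\phi$ and $\int_N|D\psi|^2<\tau$. Equations (\ref{eq:U}) and (\ref{eq:Lich}) give
\begin{align*}
\int_{\partial N}U\bigl(|\phi|^2+|\psi^-|^2\bigr)
&\le\tau+2\operatorname{Re}\int_{\partial N}\langle A\phi,\psi^-\rangle\\
&\le\tau+\int_{\partial N}\bigl(U^{-1}|A\phi|^2+U|\psi^-|^2\bigr).
\end{align*}
Cancel the terms containing $\psi^-$ and let $\tau\to0$ to obtain (\ref{eq:HM}). By (\ref{eq:local}), its two sides are $\frac12\int m|f|^2\,d^2z$ and $8\int m^{-1}|f_{\bar z}|^2\,d^2z$.
\end{proof}

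One may take $U=H/2$ when $H>0$. The next lemma supplies a positive weight on the universal covering even when $H\equiv0$.

\begin{lemma}\label{lem:weight}
Under the hypotheses of Theorem \ref{thm:main}, there is $c>0$ such that {\rm(\ref{eq:U})} holds on $N=\Mt$ with $U=H/2+c$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:top}, $\pi_1M$ contains a free group of rank at least two, so it is not amenable. The double of $\Mt$ is a normal covering of the closed double of $M$, with deck group $\pi_1M$.

Brooks \cite{Br2} proved that a normal covering of a closed manifold with non-amenable deck group has positive bottom of spectrum. This property is unaffected by a bi-Lipschitz change of metric. Applying it to even functions gives
\[
\int_{\Mt}u^2\le C\int_{\Mt}|\nabla u|^2
\]
for all compactly supported Lipschitz functions $u$ on $\Mt$, with no boundary condition.

Let $V$ be the lift of a vector field on $M$ that equals $\nu$ along $\partial M$. Then
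\[
\int_{\partial\Mt}u^2=\int_{\Mt}\operatorname{div}(u^2V)
\le C'\int_{\Mt}(u^2+|\nabla u|^2)\le c^{-1}\int_{\Mt}|\nabla u|^2
\]
for some $c>0$. Take $u=|\psi|$, and use $|\nabla|\psi||\le|\nabla\psi|$ and $R\ge0$.
\end{proof}

Every orientable three-manifold is spin, so $\Omega\subset\partial\Mt$ inherits a spin structure. It inherits another from its inclusion in $\Ch$.

\begin{lemma}\label{lem:spin}
These two spin structures on $\Omega$ are isomorphic.
\end{lemma}

\begin{proof}
They differ by a class in $H^1(\Omega,\Z/2)$. It suffices to show that they induce the same spin structure on each lift $a$ of each curve $a_j$.

The curve $a$ bounds a disc in $\Ch$, so the structure coming from $\Ch$ induces the bounding spin structure on $a$. It also bounds a properly embedded disc in $\Mt$, which we may take orthogonal to the boundary. The normal framings of $a$ in $\Mt$ defined by this disc and by $\Omega$ differ by a constant rotation. Hence the structure coming from $\Mt$ also induces the bounding one.
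\end{proof}

\begin{corollary}\label{cor:adm}
Under the hypotheses of Theorem \ref{thm:main}, the $\Gamma$-invariant metric $(H+2c)\,ds$ on $\Omega$ is admissible for the spin structure of $\Ch$.
\end{corollary}

\begin{proof}
It is complete because $\Omega/\Gamma$ is compact. The estimate follows from Proposition \ref{prop:est} and Lemmas \ref{lem:weight} and \ref{lem:spin}.
\end{proof}

\subsection{The Szeg\H{o} kernel and bounded holomorphic functions}

Let $m\,|dz|$ be admissible on $X$. Denote its distance by $d_m$, fix $x\in X$, and put
\begin{equation}\label{eq:cut}
r=d_m(x,\cdot),\qquad \chi_n=\max\bigl(0,\min(1,2-r/n)\bigr).
\end{equation}
The functions $\chi_n$ have compact support and satisfy $|(\chi_n)_{\bar z}|\le m/(2n)$. We call a half-differential $f\,(dz)^{1/2}$ \emph{square integrable} if $\int m|f|^2\,d^2z<\infty$.

\begin{proposition}\label{prop:szego}
Suppose that $X$ has an admissible metric.
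\begin{itemize}
\item[\rm(a)] Every square integrable holomorphic half-differential on $X$ vanishes.
\item[\rm(b)] For each $p\in X$ there is a meromorphic half-differential $G_p$ whose only singularity is a simple pole at $p$, and which is square integrable outside a neighbourhood of $p$.
\item[\rm(c)] Every bounded holomorphic function on $X$ is constant.
\end{itemize}
\end{proposition}

\begin{proof}
(a) If $f$ is holomorphic, then (\ref{eq:adm}) applied to $\chi_nf$ gives
\[
\int m\chi_n^2|f|^2\,d^2z\le\frac4{n^2}\int m|f|^2\,d^2z .
\]
Let $n\to\infty$.

(b) We use H\"ormander's duality argument \cite{Ho}. Choose a coordinate $z$ centred at $p$, and a smooth function $\chi$ with compact support in the chart that equals $1$ near $p$. Put $\alpha=\chi_{\bar z}/z$. By (\ref{eq:adm}), every compactly supported smooth half-differential satisfies
\[
\Bigl|\int\alpha f\,d^2z\Bigr|\le
4\Bigl(\int m^{-1}|\alpha|^2\,d^2z\Bigr)^{1/2}
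\Bigl(\int m^{-1}|f_{\bar z}|^2\,d^2z\Bigr)^{1/2}.
\]
The Riesz representation theorem therefore gives a square integrable half-differential $u\,(dz)^{1/2}$ such that
\[
\int u f_{\bar z}\,d^2z=-\int\alpha f\,d^2z
\]
for all these $f$. Thus $u_{\bar z}=\alpha$. In particular, $u$ is smooth and is holomorphic near $p$. The half-differential $G_p=(\chi/z-u)(dz)^{1/2}$ has the required properties.

(c) If $b$ is bounded and holomorphic, then $(b-b(p))\,G_p$ is holomorphic and square integrable. It vanishes by (a). Since $G_p\not\equiv0$, we have $b\equiv b(p)$.
\end{proof}

\subsection{A criterion for convergence}

\begin{proposition}\label{prop:criterion}
Let $\Gamma$ be a Schottky group of rank at least two, and give $\Omega$ the spin structure of $\Ch$. Then $\delta(\Gamma)<1$ if and only if $\Omega$ has a $\Gamma$-invariant admissible metric. For any such metric and any $x\in\Omega$,
\begin{equation}\label{eq:weighted}
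\sum_{\gamma\in\Gamma}\exp\bigl(s\,d_m(x,\gamma x)-|\gamma|\bigr)<\infty\qquad(0<s<1).
\end{equation}
\end{proposition}

\begin{proof}
Conjugate $\Gamma$ so that $\infty\in\Omega$. Let $dA$ be spherical area. For an invariant metric $m\,|dz|$, let $\hat m$ be its ratio to the spherical metric. Invariance means that
\begin{equation}\label{eq:inv}
\hat m(\gamma z)\,\|\gamma'(z)\|=\hat m(z).
\end{equation}
In Steps 1--3 we assume that $m\,|dz|$ is invariant and admissible.

\medskip\noindent
\emph{Step 1: $\delta\le1$.}
This is the classical argument for sets of analytic capacity zero \cite{Ga}. If $\delta>1$, Frostman's lemma gives a probability measure $\sigma$ on $\Lambda$ and $t>1$ such that every disc of radius $a$ has measure at most $Ca^t$. The Cauchy transform
\[
b(z)=\int\frac{d\sigma(\zeta)}{z-\zeta}
\]
is then bounded and holomorphic on $\Omega$. It is not constant, since $zb(z)\to1$ at infinity. This contradicts Proposition \ref{prop:szego}(c).

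\medskip\noindent
\emph{Step 2: the series as an integral.}
Put $d\mu=m\,d^2z$ on $\Omega\setminus\{\infty\}$, where $z$ is now the global coordinate. Fix a smooth function $\chi:\Ch\to[0,1]$ that vanishes near $\infty$ and equals $1$ outside a compact subset of $\Omega$. With $r$ as in (\ref{eq:cut}), we claim that for every real $a$,
\begin{equation}\label{eq:equiv}
\int\chi^2e^{ar}\,d\mu<\infty\iff
\sum_\gamma\exp\bigl(a\,d_m(x,\gamma x)-|\gamma|\bigr)<\infty .
\end{equation}

Choose a compact $F\subset\Omega$ whose translates cover $\Omega$. This cover has bounded multiplicity. All but finitely many translates lie in the set $\{\chi=1\}$, which is bounded in $\C$, and there $d\mu\asymp\hat m\,dA$. The remaining translates contribute a finite amount to the integral. By (\ref{eq:inv}) and (\ref{eq:dist}),
\[
\int_{\gamma F}\hat m\,dA=\int_F\hat m\,\|\gamma'\|\,dA\asymp e^{-|\gamma|}.
\]
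On $\gamma F$, the function $r$ differs from $d_m(x,\gamma x)$ by an amount bounded independently of $\gamma$. This proves (\ref{eq:equiv}).

By Step 1, (S1) and (\ref{eq:SM}), the series in (\ref{eq:equiv}) converges for every $a<0$. Hence
\begin{equation}\label{eq:subexp}
\int\chi^2e^{-sr}\,d\mu<\infty\qquad(s>0).
\end{equation}

\medskip\noindent
\emph{Step 3: exponential weights.}
The spin structure is that of $\Ch$, so $(dz)^{1/2}$ is a single-valued holomorphic section on $\Omega\setminus\{\infty\}$. For a real Lipschitz function $f$ with compact support there, (\ref{eq:adm}) becomes
\begin{equation}\label{eq:poinc}
\|f\|\le2\,\|\nabla f\| .
\end{equation}
Here the norms are those of $L^2(\mu)$, and gradients are measured in the metric $m\,|dz|$.

Fix $s\in(0,1)$. For $T>0$ put
\[
h_T=\frac s2\min(r,\,2T-r),\qquad f_T=\chi e^{h_T}.
\]
Then $|\nabla h_T|\le s/2$ and $e^{2h_T}\le e^{2sT}e^{-sr}$. By (\ref{eq:subexp}), both $f_T$ and $\nabla f_T$ belong to $L^2(\mu)$. Applying (\ref{eq:poinc}) to $\chi_nf_T$ and letting $n\to\infty$, we find
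\[
\|f_T\|\le2\|\nabla f_T\|\le s\|f_T\|+2\|e^{sr/2}\nabla\chi\| .
\]
The last term is finite and independent of $T$, so $\|f_T\|$ is bounded as $T\to\infty$. Monotone convergence gives $\int\chi^2e^{sr}d\mu<\infty$. By (\ref{eq:equiv}), this is (\ref{eq:weighted}). In particular $\sum e^{-|\gamma|}<\infty$, and so $\delta<1$ by (S1).

\medskip\noindent
\emph{Step 4: the converse.}
Assume $\delta<1$, and let $m\,|dz|$ be any invariant conformal metric. In this step $|z-w|$ denotes chordal distance, and $\theta(z)$ is the chordal distance from $z$ to $\Lambda$.

For $z\in F$ and $\xi\in\Lambda$ we have
\[
|\gamma z-\gamma\xi|^2=\|\gamma'(z)\|\,\|\gamma'(\xi)\|\,|z-\xi|^2 .
\]
Since $\Lambda$ has at least two points, the formula for the spherical derivative gives $\min_\Lambda\|\gamma'\|\asymp e^{-|\gamma|}$. Thus $\theta(\gamma z)\asymp e^{-|\gamma|}$, and (\ref{eq:inv}) shows that $\hat m\asymp1/\theta$ on $\Omega$.

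Choose $\beta$ with $1<\beta<2-\delta$. By (S2), the integral of $\theta^{-\beta}$ over any disc of radius $a$ is at most $Ca^{2-\beta}$. Splitting the sphere into the disc $|w-z|<\theta(z)/2$ and dyadic annuli around it, we obtain
\[
\int\frac{\theta(w)^{-\beta}}{|z-w|}\,dA(w)\le C\,\theta(z)^{1-\beta}.
\]
Schur's test, with the function $\theta^{1/2-\beta}$, now shows that the kernel
\[
\theta(z)^{-1/2}\,|z-w|^{-1}\,\theta(w)^{-1/2}
\]
is bounded on $L^2(dA)$.

For a smooth half-differential $\phi$ on $\Ch$, the Cauchy--Pompeiu formula gives, in spherical norms,
\[
|\phi(z)|\le C\int\frac{|\bar\partial\phi(w)|}{|z-w|}\,dA(w).
\]
Hence $\int\hat m|\phi|^2dA\le C\int\hat m^{-1}|\bar\partial\phi|^2dA$ whenever $\phi$ has compact support in $\Omega$. This is (\ref{eq:adm}) with some constant in place of $16$. A small constant multiple of $m$ is therefore admissible.
\end{proof}

\begin{remark}
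Inequality (\ref{eq:poinc}) is a weighted Hardy inequality. Such inequalities typically force the dimension of the boundary to avoid a critical value, without deciding on which side it lies (compare Koskela and Zhong \cite{KZ}). The side is decided here by Step 1, which uses (\ref{eq:adm}) for complex-valued sections.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

By Corollary \ref{cor:adm}, Proposition \ref{prop:criterion} applies to the metric $m\,|dz|=(H+2c)\,ds$. This gives $\delta<1$.

Let $d$ be the distance of $ds$ on $\Omega$. Then
\[
d_m\ge d_H+2c\,d,\qquad d_H\le(\max H)\,d .
\]
For $s<1$ close enough to $1$, it follows that $s\,d_m\ge d_H+c\,d$. By (\ref{eq:SM}), there is $\varepsilon>0$ with $c\,d(x,\gamma x)\ge\varepsilon|\gamma|-C$. Thus (\ref{eq:weighted}) implies (\ref{eq:main}). Changing $x$ changes $d_H(x,\gamma x)$ by a bounded amount, so the same $\varepsilon$ serves for every $x$. \qed

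\section{Examples and applications of the dimension bound}

\subsection{Thin perforated plates}

We now prove Theorem \ref{thm:sharp}. For small $\eta>0$ consider the plane domain
\[
P=\{|x|<1/\eta\}\setminus\bigcup_{j=1}^g\{|x-j|\le\eta\}\subset\C .
\]
Let $v$ solve $\Delta v=-1$ in $P$, with $v=0$ on $\partial P$. Then $v>0$ in $P$, and $\nabla v\ne0$ on $\partial P$ by the Hopf lemma. For $\tau>0$ the set
\begin{equation}
M_\tau=\{(x,t)\in\overline P\times\R:\ t^2\le\tau^2v(x)\}
\end{equation}
is a smooth handlebody of genus $g$.

\begin{lemma}
For fixed $P$ and all sufficiently small $\tau$, the boundary of $M_\tau$ has $H>0$.
\end{lemma}

\begin{proof}
Put $\Phi=t^2-\tau^2v$. On $\{\Phi=0\}$ we compute
\begin{align*}
|\nabla\Phi|^3H&=|\nabla\Phi|^2\Delta\Phi-\nabla^2\Phi(\nabla\Phi,\nabla\Phi)\\
&=\tau^4\bigl(2|\nabla v|^2+4v\bigr)
+\tau^6\bigl(|\nabla v|^2+\nabla^2v(\nabla v,\nabla v)\bigr).
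\end{align*}
The coefficient of $\tau^4$ is positive on the compact set $\overline P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The reflection $t\mapsto-t$ exhibits $\partial M_\tau$ as the double of its upper half $P_\tau$. The Fuchsian group uniformizing the interior of $P_\tau$ is a Schottky group for this double. The corresponding covering is defined by the kernel of the folding homomorphism $\pi_1\partial M_\tau\to\pi_1P_\tau$. Since the projection $M_\tau\to\overline P$ is a homotopy equivalence, this Fuchsian group is the Schottky group $\Gamma$ of $(M_\tau,\partial M_\tau)$.

Given $T>0$, choose $\eta$ so small that each boundary circle of $P$ is homotopic to the core of a closed annulus in $P$ of modulus at least $T$. On these annuli the metric of $P_\tau$ tends uniformly to the flat metric as $\tau\to0$. For small $\tau$, their moduli in $P_\tau$ are therefore at least $T/2$. By the Schwarz lemma, each boundary geodesic of the convex core of the hyperbolic surface $\operatorname{int}P_\tau$ has length at most $2\pi/T$.

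The convex core has area $2\pi(g-1)$. Take a test function equal to $1$ on the core and decreasing linearly to $0$ over distance $1$ in the funnels. It shows that the bottom of the spectrum satisfies
\[
\lambda_0\le\frac{(g+1)\sinh1}{(g-1)\,T}.
\]
By the theorem of Elstrodt, Patterson and Sullivan \cite{Su2}, $\lambda_0=\frac14$ if $\delta\le\frac12$, and $\lambda_0=\delta(1-\delta)$ otherwise. Hence $\delta(\Gamma)\to1$ as $T\to\infty$. Theorem \ref{thm:main} supplies the upper bound.
\end{proof}

These examples are flat. Thus the bound $\frac12$ of Schoen and Yau does not extend to mean convex boundaries, even for conformally flat manifolds.

\subsection{Minimal and constant mean curvature surfaces}

\begin{corollary}\label{cor:examples}
Let $\Sigma$ be a closed, connected, orientable surface of genus at least two, embedded in an orientable Riemannian three-manifold $Y$ with $R\ge0$.
\begin{itemize}
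\item[\rm(a)] If $\Sigma$ bounds a compact domain for which $H\ge0$, then the Schottky group of that domain has $\delta<1$.
\item[\rm(b)] If $Y$ is closed and $\Sigma$ is minimal, then each side of $\Sigma$ determines a Schottky uniformization with $\delta<1$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) is a case of Theorem \ref{thm:main}. For (b), cut $Y$ along $\Sigma$ and apply the theorem to each of the two resulting boundary components.
\end{proof}

Part (a) includes constant mean curvature surfaces that bound a compact domain on their mean convex side. Part (b) includes all embedded minimal surfaces of genus at least two in $S^3$. It also includes the orientable compact quotients of non-planar embedded triply periodic minimal surfaces, for which both $R$ and $H$ vanish identically.

\begin{corollary}\label{cor:series}
In the setting of Theorem \ref{thm:main}, the series {\rm(\ref{eq:B})} converges absolutely, and locally uniformly away from its poles. Its sum is the fundamental bi-differential normalized on the meridians $a_j$. On compact subsets of $\Omega\times\Omega$, the terms with $d_H(x,\gamma x)>T$ contribute $O(e^{-T})$ as $T\to\infty$.
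\end{corollary}

\begin{proof}
On a compact subset of $\Omega\times\Omega$, all but finitely many terms have spherical norm $O(e^{-|\gamma|})$, by (\ref{eq:dist}). The convergence and the tail estimate follow from (\ref{eq:main}).

The sum is symmetric and is $\Gamma$-invariant in each variable. On $\Sigma\times\Sigma$ its only singularity is a double pole on the diagonal, with leading coefficient $1$. Each term is the differential in $z$ of a rational function, and the $a_j$ lift to closed curves in $\Omega$. Hence all $a$-periods vanish. These properties characterize the fundamental bi-differential \cite{Fay}.
\end{proof}

Let $b_1,\dots,b_g$ complete the $a_j$ to a canonical homology basis. Represent $b_j$ by a path in $\Omega$ from $w_0$ to $\gamma_jw_0$. Integrating (\ref{eq:B}) along this path gives the normalized holomorphic differentials as absolutely convergent series,
\begin{equation}
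\omega_j(z)=\frac1{2\pi i}\sum_{\gamma\in\Gamma}
\Bigl(\frac1{z-\gamma\gamma_jw_0}-\frac1{z-\gamma w_0}\Bigr)dz .
\end{equation}

Finally, the mean curvature controls each multiplier of $\Gamma$. Every $\gamma\ne1$ is conjugate to a map $z\mapsto q_\gamma z$ with $0<|q_\gamma|<1$. Put
\[
\ell_H(\gamma)=\lim_{n\to\infty}\frac{d_H(x,\gamma^nx)}n ,
\]
where the limit exists by subadditivity.

\begin{corollary}
In the setting of Theorem \ref{thm:main}, $|q_\gamma|<e^{-\ell_H(\gamma)}$ for every $\gamma\ne1$.
\end{corollary}

\begin{proof}
The terms of (\ref{eq:main}) are bounded, so $d_H(x,\gamma^nx)\le(1-\varepsilon)|\gamma^n|+C$. Divide by $n$ and use $|\gamma^n|/n\to-\log|q_\gamma|>0$.
\end{proof}

\begin{remark}
In genus one the two sides can be equal. For the product of a flat disc of radius $a$ with a circle of length $L$, the generator has $\ell_H=L/a$ and $|q|=e^{-L/a}$.
\end{remark}

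\end{document}
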